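\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{setting}[thm]{Setting}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
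\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{Im}

\title{The $p$-adic Jacquet--Langlands functor and Gelfand--Kirillov dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomology of the Lubin--Tate tower gives functors, constructed by Scholze, from admissible mod $p$ representations of $\GL_n(F)$ to admissible representations of the unit group of a division algebra. We prove that these functors never increase the Gelfand--Kirillov dimension, for every $n$ and every $p$-adic field $F$. This was conjectured by Hansen and Mann.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\bQ_p$, let $C$ be a completed algebraic closure of $F$, and let $n\geq 2$. Put $G\coloneqq\GL_n(F)$ and $H\coloneqq D^\times$, where $D$ is the central division algebra over $F$ of invariant $1/n$. The Lubin--Tate space at infinite level is an $H$-equivariant $G$-torsor over $\bP^{n-1}_C$. Hence a smooth $\bF_p$-representation $\pi$ of $G$ defines an \'etale sheaf $\cF_\pi$ on $\bP^{n-1}_C$, and the groups
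\[
\cJ^i(\pi)\coloneqq H^i(\bP^{n-1}_C,\cF_\pi)
\]
are smooth representations of $H$. These functors were introduced in \cite{sch18} as a candidate for a mod $p$ Jacquet--Langlands correspondence. It is proved there that $\cJ^i(\pi)$ is admissible whenever $\pi$ is. The size of an admissible representation is measured by the following invariant.

\begin{dfn}
Let $V$ be an admissible smooth $\bF_p$-representation of a $p$-adic Lie group $L$. Choose a uniform open pro-$p$ subgroup $K\subset L$, and let $\fm$ be the maximal ideal of $\bF_p[[K]]$. The \emph{Gelfand--Kirillov dimension} $\dim_L V$ is the Krull dimension of $\gr_\fm(V^\vee)$ over the polynomial ring $\gr_\fm\bF_p[[K]]$. It does not depend on $K$. For $V\neq0$, it is the integer $\delta$ such that $\dim_{\bF_p}V^{K^{p^m}}$ has order of growth $p^{\delta m}$ (see \cite{ep20}).
\end{dfn}

Hansen and Mann proved that
\[
\dim_H\cJ^i(\pi)\leq\dim_G\pi+N_\pi\leq\dim_G\pi+2n-2,
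\]
where $N_\pi\geq0$ is the least integer such that $\cJ^i(\pi)=0$ for all $i>N_\pi$ (\cite[Theorem 1.5]{hm22}). They conjectured that the error term can be removed (\cite[Conjecture 4.7]{hm22}). Our main result is a proof of this conjecture.

\begin{mainthm}[see Theorem \ref{main}]\label{thmA}
For every admissible smooth $\bF_p$-representation $\pi$ of $\GL_n(F)$ and every $i\geq0$, we have
\[
\dim_{D^\times}\cJ^i(\pi)\leq\dim_{\GL_n(F)}\pi.
\]
\end{mainthm}

\begin{rem}
There is no restriction on $p$, $n$ or $F$, and $\pi$ need not have finite length or a central character. Equality occurs, for example, when $i=1$ and $\pi$ is a generic principal series of $\GL_2(\bQ_p)$ with $p>3$ (\cite{pas22}, \cite[\S1]{hm22}).
\end{rem}

\begin{rem}
When $n=2$, sharp dimension bounds for representations of $D^\times$ are known in the presence of an infinitesimal character or of a global origin; see \cite{pas22,hw22,dps23} for $F=\bQ_p$, and \cite{sor26,dl26} for more general fields. The proof of Theorem \ref{thmA} is local and uses neither kind of input. It does not use the duality theorem on which the bound of Hansen and Mann is based, either.
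\end{rem}

We record two consequences. The deduction of the first one from the conjecture is due to Hansen and Mann (\cite[Proposition 4.9]{hm22}).

\begin{mainthm}[see Corollary \ref{top degree} and Corollary \ref{banach}]\label{thmB}\noindent
\begin{enumerate}
\item If $\pi$ is admissible and has a central character, then $\cJ^{2n-2}(\pi)$ is a finite-dimensional vector space.
\item Let $\Pi^\circ$ be the unit ball of an admissible unitary $\bQ_p$-Banach representation of $G$, and put $A\coloneqq\varprojlim_s\cJ^i(\Pi^\circ/p^s)$. Then $\dim_H(A/p)\leq\dim_G(\Pi^\circ/p)$.
\end{enumerate}
\end{mainthm}

\begin{rem}
The framework of our proof is that of the finiteness theorems in \cite{sch13,sch18}: one passes to $\cO^+/p$-coefficients, shrinks affinoid subsets, and exchanges the Lubin--Tate tower with the Drinfeld tower. Two estimates make this argument quantitative without any loss in the exponent. Write $G_m$ and $H_m$ for the $m$-th congruence subgroups.
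\begin{itemize}
\item Up to small torsion, $G_{m+o(m)}$ acts trivially on the local $\cO^+/p$-cohomology of the Drinfeld space of level $H_m$ (Proposition \ref{trivial action}). This lets us replace $\pi$ by finite-dimensional representations of dimension at most $p^{(\dim_G\pi+o(1))m}$.
\item A representation of dimension $r$ and level $G_j$ contributes $O(rj^{n-1})$ generators to the local cohomology (Proposition \ref{local estimate}).
\end{itemize}
For the second estimate, we adjoin $p^l$-th roots of the coordinates, with $l=O(j)$. A direct count then loses a factor $p^{l(n-1)}$, which is too much. We recover almost all of it from the commutation relation between these roots and their Galois group (Lemma \ref{heisenberg}). In characteristic zero, related comparisons between the two group actions on the tower appear in \cite{pan22,drc24}.
\end{rem}

The paper is arranged as follows. Section \ref{sec setup} collects the facts we need about the two towers. In Section \ref{sec width}, we introduce a measure of size for $\cO_C$-modules and prove a local-to-global principle for it. Section \ref{sec toric} treats local systems of finite rank, and Section \ref{sec drinfeld} treats the Drinfeld tower. Theorem \ref{thmA} and Theorem \ref{thmB} are proved in Section \ref{sec proof}. The appendix contains standard estimates for the cohomology of uniform groups.

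\subsection*{Notation and conventions}
\begin{itemize}
\item We put $d\coloneqq n-1$ and $\nu\coloneqq n^2[F:\bQ_p]$.
\item The valuation $v$ on $C$ satisfies $v(p)=1$, and $|x|=p^{-v(x)}$. The letter $\ep$ denotes a positive rational number, and $p^\ep\in\cO_C$ is an element of valuation $\ep$. Almost mathematics refers to the maximal ideal of $\cO_C$.
\item Rigid spaces are separated and defined over $C$. Their cohomology is \'etale cohomology. Polydiscs are closed unless otherwise stated.
\item For a uniform pro-$p$ group $K$, we put $K_m\coloneqq K^{p^m}$.
\item For a $p$-adic Lie group $K$, the bounded below derived category of smooth $\bF_p$-representations is denoted by $D^+(K)$. Tensor products with such representations are taken over $\bF_p$.
\end{itemize}

\section{Setups for the two towers}\label{sec setup}

Put $G^\circ\coloneqq\GL_n(\cO_F)$ and
\[
G_m\coloneqq1+p^{m+2}M_n(\cO_F),\qquad H_m\coloneqq1+p^{m+2}\cO_D\qquad(m\geq0).
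\]
These are uniform groups of dimension $\nu$, and $G_m=G_0^{p^m}$, $H_m=H_0^{p^m}$.

Let $X\coloneqq\bP^d_C$, let $\Omega\subset\bA^d_C$ be the Drinfeld space, and let $\cM$ be the Lubin--Tate space at infinite level over $C$. It is a perfectoid space with a continuous action of $G\times H$, and there are equivariant period maps
\[
X\longleftarrow\cM\longrightarrow\Omega
\]
which are a $G$-torsor and an $H$-torsor, respectively (\cite{sw13}; see also \cite[\S3]{sch18} and \cite[\S1]{hm22}). The group $G$ acts on $\Omega$ by projective linear transformations. The quotient of $\cM$ by a compact open subgroup of $G$ (resp.\ $H$) is a rigid space, \'etale over $X$ (resp.\ $\Omega$), on which the other group acts continuously. In particular, each of its quasi-compact open subsets is stable under an open subgroup. The space $\cM/G^\circ$ is a disjoint union of open polydiscs.

Let $X^{\mathrm B}$ be the Berkovich space of $X$, which is compact Hausdorff. By a \emph{neighborhood} of a closed subset $Z\subset X^{\mathrm B}$, we always mean a quasi-compact open $U\subset X$ such that $Z$ lies in the topological interior of $U^{\mathrm B}$. The sets $U^{\mathrm B}$ obtained in this way form a fundamental system of topological neighborhoods of $Z$.

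\begin{lem}\label{section}
Every $x\in X^{\mathrm B}$ has a neighborhood over which $\cM/G^\circ\to X$ has a section.
\end{lem}

\begin{proof}
The geometric fiber over $x$ is $G/G^\circ$. The Galois group of the completed residue field of $x$ acts on it through a compact subgroup of $G$, and so fixes a lattice. Hence $x$ has a preimage with the same completed residue field. Since $\cM/G^\circ$ has no boundary, the map is \'etale in the sense of Berkovich, and it is a local isomorphism at this preimage (\cite[Theorem 3.4.1]{ber93}).
\end{proof}

Let $K$ be a compact $p$-adic Lie group acting continuously on a quasi-compact space $Z$, which is either a rigid space or an open subset of $\cM$. We write $R\Gamma([Z/K],-)$ for the cohomology of the equivariant \'etale site of \cite[\S2]{sch18}. We use the following standard properties.
\begin{itemize}
\item For an equivariant sheaf $\cF$ of $\bF_p$-vector spaces, $R\Gamma(Z,\cF)$ is naturally an object of $D^+(K)$. For $\tau\in D^+(K)$, the projection formula gives
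\begin{equation}\label{projection}
R\Gamma([Z/K],\tau\otimes\cF)\cong R\Gamma(K,\tau\otimes R\Gamma(Z,\cF)).
\end{equation}
\item There are Hochschild--Serre spectral sequences for open normal subgroups. There are Mayer--Vietoris and \v{C}ech sequences for finite covers by stable quasi-compact open subsets.
\item If $W\subset\cM$ is quasi-compact open and stable under $G^\circ\times H_m$, then
\begin{equation}\label{switch}
[(W/G^\circ)/H_m]\cong[W/(G^\circ\times H_m)]\cong[(W/H_m)/G^\circ],
\end{equation}
compatibly with the sheaves $\cO^+/p$.
\end{itemize}

Put $\cJ(\pi)\coloneqq R\Gamma(X,\cF_\pi)$.

\begin{thm}[{\cite[Theorem 3.2]{sch18}}]\label{scholze}
Let $\pi$ be admissible. Then $\cJ^i(\pi)$ is admissible and vanishes for $i>2d$. Moreover, the natural map
\[
\cJ^i(\pi)\otimes\cO_C/p\to H^i(X,\cF_\pi\otimes\cO^+/p)
\]
is an almost isomorphism.
\end{thm}

\section{Widths of \texorpdfstring{$\cO_C$}{OC}-modules}\label{sec width}

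\subsection{Widths and commutation relations}

\begin{dfn}
The \emph{width} $w(M)\in\bZ_{\geq0}\cup\{\infty\}$ of an $\cO_C$-module $M$ is the supremum of the minimal numbers of generators of its finitely generated submodules. For a rational number $\alpha\geq0$, we put $w_\alpha(M)\coloneqq w(p^\alpha M)$.
\end{dfn}

\begin{lem}\label{width}\noindent
\begin{enumerate}
\item If $N$ is a subquotient of $M$, then $w_\alpha(N)\leq w_\alpha(M)$.
\item If $M$ is generated by $r$ elements, then $w(M)\leq r$.
\item If $0\to M'\to M\to M''\to0$ is exact, then $w_{\alpha+\beta}(M)\leq w_\alpha(M')+w_\beta(M'')$.
\item We have $w_\alpha(M^{\oplus r})=r\cdot w_\alpha(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is clear. Assertion (2) follows from it, because a finitely generated submodule of $\cO_C^r$ is free of rank at most $r$.

For (3), let $N\subset M$ be finitely generated. Then $p^\beta N=N_1+N_2$, where $N_1$ is generated by at most $w_\beta(M'')$ elements and $N_2$ is a finitely generated submodule of $M'$. Multiplying by $p^\alpha$ gives the claim. Finally, (4) follows from (3) and the fact that the minimal number of generators over a local ring is additive in direct sums.
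\end{proof}

\begin{lem}\label{heisenberg}
Let $l\geq1$, and let $\xi\in\cO_C$ be a primitive $p^l$-th root of unity. Let $Q$ be an $\cO_C$-module with automorphisms $\gamma$ and $t$ such that $\gamma t=\xi t\gamma$. Let $Z$ be the kernel or the cokernel of $\gamma-1$. Then, for $\alpha\geq0$ and $\ep\leq1$,
\[
w_{\alpha+\ep}(Z)\leq\frac{pl}{\ep}\,p^{-l}\,w_\alpha(Q).
\]
\end{lem}

\begin{proof}
Let $u\geq0$ be the least integer with $p^u\geq l/\ep$. Since $p^u\leq pl/\ep$, it suffices to show that $p^{l-u}w_{\alpha+\ep}(Z)\leq w_\alpha(Q)$. This is trivial if $u\geq l$, so we assume $u<l$.

Put $I\coloneqq\{0,\dots,p^{l-u}-1\}$, and fix $i\in I$. For $0\leq b<l-u$, there are $p^{l-u-b-1}(p-1)$ elements $i'\in I$ with $v(i-i')=b$. For each of them, $v(\xi^i-\xi^{i'})=1/(p^{l-b-1}(p-1))$. Therefore
\[
v\Big(\prod_{i'\in I\setminus\{i\}}(\xi^i-\xi^{i'})\Big)=(l-u)p^{-u}\leq\ep.
\]
By Lagrange interpolation, there are polynomials $f_i$ over $\cO_C$ such that $f_i(\xi^i)=p^\ep$ and $f_i(\xi^{i'})=0$ for $i'\in I\setminus\{i\}$.

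Suppose that $Z$ is the kernel. Then $\gamma$ acts on $t^iZ$ by $\xi^i$. Hence, for $z_i\in Z$, the map
\[
Q\to Q^I,\qquad q\mapsto(t^{-i}f_i(\gamma)q)_i
\]
sends $\sum_it^iz_i$ to $(p^\ep z_i)_i$. Suppose next that $Z$ is the cokernel, and consider
\[
Q\to Z^I,\qquad q\mapsto([t^{-i}q])_i.
\]
Since $[t^{-i}\gamma q]=\xi^i[t^{-i}q]$, this map sends $f_i(\gamma)t^iq$ to the vector with entry $p^\ep[q]$ at $i$ and zero elsewhere. In both cases $(p^{\alpha+\ep}Z)^I$ is a subquotient of $p^\alpha Q$, and we conclude by Lemma \ref{width}.
\end{proof}

\subsection{Small sequences}\label{subsec small}

Fix an integer $\delta\geq0$. By a \emph{sequence}, we mean a family $M=(M_m)$ of $\cO_C$-modules defined for all sufficiently large integers $m$. Morphisms are also defined for large $m$, and two morphisms are identified when they eventually agree. Sequences form an abelian category.

\begin{dfn}
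A sequence $M$ is \emph{small} if, for every $\ep$, we have $w_\ep(M_m)\leq p^{(\delta+o(1))m}$ as $m\to\infty$. It is \emph{null} if, for every $\ep$, we have $p^\ep M_m=0$ for large $m$. A morphism is called small (resp.\ null) if its image is so. A direct system of sequences is \emph{essentially small} (resp.\ \emph{essentially null}) if each term maps to some later term by a small (resp.\ null) morphism.
\end{dfn}

\begin{rem}\label{serre}
Null sequences are small. By Lemma \ref{width}, both classes are Serre subcategories, and a morphism is small (resp.\ null) exactly when it vanishes in the corresponding quotient category. It follows that essentially small (resp.\ essentially null) systems are stable under subquotients and extensions. In particular, if all terms on some page of a first quadrant spectral sequence of direct systems have one of these properties, then so does the abutment in each degree.
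\end{rem}

The next lemma adapts Wilder's finiteness argument for the cohomology of compact spaces (cf.\ \cite[II.17]{bre97}).

\begin{lem}\label{wilder}
Let $U\mapsto E^i(U)$, for $i\geq0$, be contravariant functors from quasi-compact open subsets of $X$ to sequences. Suppose that they have functorial Mayer--Vietoris long exact sequences, with $E^{-1}=0$. Suppose also that, for all $i$ and $x\in X^{\mathrm B}$, the system $E^i(U)$ indexed by the neighborhoods of $x$ is essentially small. Then $E^i(X)$ is small for every $i$.
\end{lem}

\begin{proof}
We work modulo small sequences. We prove by induction on $i\geq-1$ that, for every closed $Z\subset X^{\mathrm B}$ and every neighborhood $U$ of $Z$, there is a neighborhood $U'\subset U$ of $Z$ such that $E^i(U)\to E^i(U')$ is zero. The case $Z=X^{\mathrm B}$ is the lemma.

Fix $U$. Call a closed subset of $X^{\mathrm B}$ lying in the interior of $U^{\mathrm B}$ \emph{good} if it has such a neighborhood $U'$. By the hypothesis and compactness, $Z$ is a finite union of good subsets. Hence it suffices to show that the union of two good subsets $Z_1,Z_2$ is good. Let $U_1,U_2$ be the corresponding neighborhoods.

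By induction, $Z_1\cap Z_2$ has a neighborhood $V\subset U_1\cap U_2$ such that $E^{i-1}(U_1\cap U_2)\to E^{i-1}(V)$ is zero. Since $X^{\mathrm B}$ is compact Hausdorff, there are neighborhoods $U'_a\subset U_a$ of $Z_a$ with $U'_1\cap U'_2\subset V$. The map $E^i(U)\to E^i(U_1\cup U_2)$ factors through the image of $E^{i-1}(U_1\cap U_2)$, and this image maps to zero in $E^i(U'_1\cup U'_2)$.
\end{proof}

\section{Local systems on toric charts}\label{sec toric}

Let $\bT\coloneqq\mathrm{Sp}\,C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$. Let $\bT_k\to\bT$ be the cover obtained by adjoining all $T_i^{1/p^k}$. Put
\[
A_k\coloneqq\cO_C[T_1^{\pm1/p^k},\dots,T_d^{\pm1/p^k}],\qquad A_\infty\coloneqq\bigcup_kA_k.
\]
Fix a compatible system of $p$-power roots of unity, written $\zeta^\alpha$ for $\alpha\in\bZ[1/p]/\bZ$. The group $\Gamma\coloneqq\bZ_p^d$, with basis $\gamma_1,\dots,\gamma_d$, acts by $\gamma_iT^\alpha=\zeta^{\alpha_i}T^\alpha$ for $\alpha\in\bZ[1/p]^d$.

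An affinoid $Y$ over $\bT$ is called \emph{standard} if $Y\to\bT$ is a composite of rational embeddings and finite \'etale maps. For such $Y$, put
\[
Y_k\coloneqq Y\times_\bT\bT_k,\qquad B(Y)\coloneqq\varinjlim_k\cO^+(Y_k)/p.
\]
By \cite[Lemmas 4.5, 4.10 and 4.12]{sch13}, the limit $Y_\infty$ is affinoid perfectoid, $B(Y)\to H^0(Y_\infty,\cO^+/p)$ is an almost isomorphism, and $H^b(Y_\infty,L\otimes\cO^+/p)$ is almost zero for $b>0$ and every $\bF_p$-local system $L$.

We use this in the following form. Let $\widetilde Y\to Y$ be a torsor under a finite group $\Delta$. For a finite-dimensional representation $\sigma$ of $\Delta$, let $\cF_\sigma$ be the associated local system. Then the functor $\sigma\mapsto(\sigma\otimes B(\widetilde Y))^\Delta$ is almost exact, and there is a natural almost isomorphism
\begin{equation}\label{gamma}
H^b\big(\Gamma,(\sigma\otimes B(\widetilde Y))^\Delta\big)\to H^b(Y,\cF_\sigma\otimes\cO^+/p).
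\end{equation}

\subsection{Radii of \'etale maps}

\begin{dfn}
Let $T\colon Y\to\bT$ be standard, and let $a\geq1$ be an integer. We say that $Y$ \emph{has radius $p^{-a}$} if, for each $y\in Y(C)$, the map $T$ has a section $s_y$ passing through $y$ over the polydisc of radius $p^{-a}$ centered at $T(y)$. This section is unique. Its image is called a \emph{sheet} of radius $p^{-a}$.
\end{dfn}

This property is preserved when $a$ is increased. Put
\[
\lambda(m)\coloneqq m+\lceil\log_2(m+1)\rceil.
\]
The splitting of \'etale covers on smaller discs is classical (cf.\ \cite{lut93}). For us, it is essential that $\lambda(m)=m+o(m)$.

\begin{lem}\label{radius}\noindent
\begin{enumerate}
\item Every standard $Y$ has radius $p^{-a}$ for some $a$.
\item Suppose that $Y$ has radius $p^{-a}$. If $K$ is a uniform group, then every $K/K_m$-torsor over $Y$ has radius $p^{-a-\lambda(m)}$.
\end{enumerate}
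\end{lem}

\begin{proof}
(1): By \cite[Proposition 1.7.1]{hub96}, we can write $\cO(Y)=\cO(\bT)\langle z_1,\dots,z_r\rangle/(f_1,\dots,f_r)$ with $\det(\partial f_i/\partial z_{i'})$ invertible in $\cO(Y)$. The coefficients of the $f_i$ are bounded, and the inverse Jacobian is bounded on $Y$. Hence Hensel's lemma produces sections on polydiscs whose radius is independent of $y$.

(2): A $\bZ/p^u$-torsor on a polydisc is obtained by extracting a $p^u$-th root of a unit, since the Picard group is trivial. Up to a constant, this unit is $1+h$, where $|h|<1$ and $h$ vanishes at a given center. After the radius is multiplied by $p^{-u-1}$, we have $|h|<p^{-u-1}$, and the binomial series for $(1+h)^{1/p^u}$ converges. Thus every torsor under a finite abelian group killed by $p^u$ splits on this smaller polydisc.

Put $m_i\coloneqq\min(2^i-1,m)$. Since $[K_l,K_l]\subset K_{2l+1}$, the group $K_{m_i}/K_{m_{i+1}}$ is abelian and is killed by $p^{m_{i+1}-m_i}$. We pull back the given torsor to a sheet of $Y$ and apply the previous paragraph to these groups in turn. There are $\lceil\log_2(m+1)\rceil$ steps, and so the radius is multiplied by $p^{-\lambda(m)}$ in total.
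\end{proof}

\begin{construction}\label{disc}
Suppose that $Y$ has radius $p^{-a}$, and let $l\geq a$. Let $\bD_l$ be the polydisc with coordinates $z=(z_1,\dots,z_d)$ defined by $v(z_i-1)\geq p^{a-l}$. We have $v(x^p-1)\geq\min(pv(x-1),1+v(x-1))$ for $x\in\cO_C$. Hence, on $\bD_l$,
\[
v(z_i^{p^{l-a}}-1)\geq1,\qquad v(z_i^{p^l}-1)\geq a.
\]
Write a point of $Y_l(C)$ as $(y,\theta)$, with $\theta^{p^l}=T(y)$. Using coordinatewise multiplication, we obtain a morphism
\[
\phi_{y,\theta}\colon\bD_l\to Y_l,\qquad z\mapsto\big(s_y(z^{p^l}T(y)),\,z\theta\big).
\]
\end{construction}

\subsection{Normalized traces}

The following is an effective form of the estimate for Tate's normalized traces (cf.\ \cite{tat67}, \cite[Lemma 4.5]{sch13}). The required level depends only on the radius.

\begin{lem}\label{trace}
Suppose that $Y$ has radius $p^{-a}$. Let $e\geq0$ be an integer with $dp^{-e}\leq\ep$, and put $k\coloneqq a+e$. Then, for every $l\geq k$,
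\[
p^\ep\cO^+(Y_l)\subset\cO^+(Y_k)\otimes_{A_k}A_l\subset\cO^+(Y_l).
\]
\end{lem}

\begin{proof}
We can write $f\in\cO(Y_l)$ uniquely as $\sum_\alpha T^\alpha f_\alpha$ with $f_\alpha\in\cO(Y_k)$, where $\alpha$ runs through representatives of $p^{-l}\bZ^d/p^{-k}\bZ^d$. Here $f_\alpha$ is the average of $T^{-\alpha}f$ under $p^k\Gamma/p^l\Gamma$. It suffices to show that the average of any $f\in\cO^+(Y_l)$ has valuation at least $-\ep$ at each point $(y,\theta)\in Y_l(C)$.

Put $q\coloneqq p^{l-k}$ and $t\coloneqq p^{a-l}$, so that $qt=p^{-e}\leq1$. The group $\mu_q^d$ lies in $\bD_l$, and $\phi_{y,\theta}(z)=(y,z\theta)$ for $z\in\mu_q^d$. Thus we have to average
\[
f\circ\phi_{y,\theta}=\sum_{\beta\in\bZ_{\geq0}^d}c_\beta(z-1)^\beta,\qquad v(c_\beta)\geq-t\sum_i\beta_i,
\]
over $\mu_q^d$. In one variable, the average of $(z-1)^b$ over $\mu_q$ is its constant coefficient in $\bZ[z]/(z^q-1)$. Since $(z-1)^q$ is divisible by $p$ in this ring, that average is divisible by $p^{\lfloor b/q\rfloor}$. Finally,
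\[
\lfloor b/q\rfloor-bt\geq\lfloor b/q\rfloor(1-qt)-qt\geq-p^{-e}.
\]
Hence the average of each term has valuation at least $-dp^{-e}$.
\end{proof}

\begin{rem}\label{decomposition}
In the situation of Lemma \ref{trace}, put $\widetilde B(Y)\coloneqq(\cO^+(Y_k)/p)\otimes_{A_k}A_\infty$. The inclusion and the multiplication by $p^\ep$ induce maps
\[
\iota\colon\widetilde B(Y)\to B(Y),\qquad\kappa\colon B(Y)\to\widetilde B(Y),
\]
both of whose composites are $p^\ep$. They are $A_\infty$-linear, $\Gamma$-equivariant, and functorial for maps over $\bT$ between standard affinoids of radius $p^{-a}$.

Let $Q$ be an $A_k/p$-module with a semilinear action of $\Gamma/p^k\Gamma$. Then $Q\otimes_{A_k}A_\infty$ is the $\Gamma$-equivariant direct sum of $Q\otimes_{A_k}A_{k+e}$ and modules $T^\alpha Q$ with $\alpha\notin p^{-k-e}\bZ^d$. On each of the latter, some $\gamma_i^{p^k}$ acts by a root of unity $\xi$ of order at least $p^{e+1}$. Its $\Gamma$-cohomology is therefore killed by $\xi-1$, and hence by $p^\ep$.
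\end{rem}

\begin{lem}\label{finite level}
In the situation of Lemma \ref{trace}, let $l\geq a+2e+1$. Then the cokernel of the natural map
\[
H^b(\Gamma/p^l\Gamma,\cO^+(Y_l)/p)\to H^b(Y,\cO^+/p)
\]
is killed by $p^{3\ep}$.
\end{lem}

\begin{proof}
Put $Q\coloneqq\cO^+(Y_{l-1})/p$. By Remark \ref{decomposition}, the cokernel of $H^b(\Gamma,Q)\to H^b(\Gamma,B(Y))$ is killed by $p^{2\ep}$. In view of \eqref{gamma}, it remains to show that the inflation $H^b(\Gamma/p^l\Gamma,Q)\to H^b(\Gamma,Q)$ is surjective.

We compute the source with the tensor product of the periodic resolutions for the $d$ cyclic factors. The norm operators $(\gamma_i-1)^{p^l-1}$ vanish on $Q$, because $(\gamma_i-1)^{p^{l-1}}$ does. Hence the resulting complex is a direct sum of shifts of the Koszul complex of $\gamma_1-1,\dots,\gamma_d-1$ on $Q$. The inflation is the projection onto the unshifted summand.
\end{proof}

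\subsection{The estimate for local systems}

\begin{setting}\label{setting local}
Let $U'\subset U$ be rational subsets of $\bT$. Assume that $U'$ is relatively compact in $U$ over $C$, and that $|T_i-1|\leq|p|$ on $U$ for all $i$. Let $W\to U$ be a $G^\circ$-torsor. Put $Y^j\coloneqq W/G_j$, and let $Y'^j\subset Y^j$ be the preimage of $U'$.
\end{setting}

\begin{prop}\label{local estimate}
In Setting \ref{setting local}, for every $\ep$ there is a constant $c$ with the following property. For all $j\geq1$ and $b\geq0$, and every representation $\sigma$ of $G^\circ/G_j$ of finite dimension $r$,
\[
w_\ep\Big(\im\big(H^b(U,\cF_\sigma\otimes\cO^+/p)\to H^b(U',\cF_\sigma\otimes\cO^+/p)\big)\Big)\leq c\,r\,j^d.
\]
\end{prop}

\begin{proof}
We may assume $r\geq1$ and $\ep\leq1$. It suffices to bound $w_{c_d\ep}$ for some constant $c_d$ depending only on $d$.

Choose $a_0$ such that $Y^0$ and $Y'^0$ have radius $p^{-a_0}$, and choose $e$ with $dp^{-e}\leq\ep$. Put
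\[
k\coloneqq a_0+\lambda(j)+e,\qquad l\coloneqq k+e.
\]
By Lemma \ref{radius}, Remark \ref{decomposition} applies to $Y^j$ and $Y'^j$ with this $k$. Set
\[
N\coloneqq(\sigma\otimes B(Y^j))^{G^\circ},\qquad N_k\coloneqq(\sigma\otimes\cO^+(Y^j_k)/p)^{G^\circ},
\]
and define $N'$ and $N'_k$ in the same way over $U'$. Let $Q$ be the image of $N_k\to N'_k$.

\smallskip
\emph{Step 1. There is a constant $c_0$, independent of $j$ and $\sigma$, such that $p^{4\ep}Q$ lies in an $A_\infty$-submodule of $\sigma\otimes\widetilde B(Y'^j)$ generated by $c_0r$ elements.}

Put $k_0\coloneqq a_0+e$. The affinoid $Y'^0_{k_0}$ is relatively compact in $Y^0_{k_0}$, so the restriction of functions is completely continuous. Hence the image of $\cO^+(Y^0_{k_0})$ in $\cO^+(Y'^0_{k_0})/p$ is a subquotient of a finitely generated $\cO_C$-module. In particular, it is almost finitely generated (cf.\ the proof of \cite[Lemma 5.6]{sch13}). Combining this with Lemma \ref{trace} for $Y^0$, we obtain $b_1,\dots,b_{c_0}\in B(Y'^0)$ such that
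\[
p^{2\ep}\im\big(B(Y^0)\to B(Y'^0)\big)\subset\sum_iA_\infty b_i.
\]

Now consider the $B(Y^0)$-module $\widehat N\coloneqq(\sigma\otimes B(Y^j))^{G_0}$, which contains $N$. Since $G_0$ is a pro-$p$ group, $\sigma|_{G_0}$ is a successive extension of $r$ trivial representations. By almost exactness, $\widehat N$ has a filtration with $r$ graded pieces, each almost isomorphic to $B(Y^0)$. In each piece, choose an element generating a submodule with cokernel killed by $p^{\ep/r}$. Lifting these gives $n_1,\dots,n_r\in\widehat N$ with $p^\ep\widehat N\subset\sum_tB(Y^0)n_t$.

Write $n'_t$ for the restriction of $n_t$. In $\sigma\otimes B(Y'^j)$, we then have
\[
p^{3\ep}\iota(Q)\subset\sum_{i,t}A_\infty b_in'_t.
\]
Applying $\kappa$ finishes this step.

\smallskip
\emph{Step 2. We have $w_{4\ep}(Q)\leq c_0rp^{kd}$.}

Let $z_1,\dots,z_{c_0r}$ be the generators found in Step 1, and let $P\subset p^{4\ep}Q$ be a finitely generated $\cO_C$-submodule. For a sufficiently large $k'\geq k$, we have $P\subset L\coloneqq\sum_iA_{k'}z_i$. Each $T_i$ acts as the identity on $\widetilde B(Y'^j)$, because $|T_i-1|\leq|p|$. Hence $L$ is generated over $\cO_C$ by $c_0rp^{k'd}$ elements.

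On the other hand, $L$ contains the modules $T^\alpha P$, where $\alpha$ runs through representatives of $p^{-k'}\bZ^d/p^{-k}\bZ^d$. Their sum is direct by the definition of $\widetilde B(Y'^j)$. Lemma \ref{width} gives $p^{(k'-k)d}w(P)\leq c_0rp^{k'd}$, as required.

\smallskip
\emph{Step 3. We bound the cohomology.}

Put $Q_l\coloneqq Q\otimes_{A_k}A_l$. By Step 2, $w_{4\ep}(Q_l)\leq c_0rp^{ld}$. For each $i$, the pair $(\gamma_i,T_i^{1/p^l})$ satisfies the relation in Lemma \ref{heisenberg}, and pairs with different indices commute. Let $Z$ be obtained from $Q_l$ by taking the kernel or the cokernel of $\gamma_i-1$ for $i=1,\dots,d$ in turn. Applying that lemma $d$ times gives
\[
w_{(4+d)\ep}(Z)\leq(pl/\ep)^dc_0r.
\]
The group $H^b(\Gamma,Q_l)$ is computed by a Koszul complex. Hence it has a filtration with at most $2^d$ graded pieces, each of which is a subquotient of such a module $Z$. Thus
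\[
w_{2^d(4+d)\ep}\big(H^b(\Gamma,Q_l)\big)\leq2^d(pl/\ep)^dc_0r.
\]

The restriction $N\to N'$, multiplied by $p^\ep$, factors as
\[
N\xrightarrow{\kappa}N_k\otimes_{A_k}A_\infty\to Q\otimes_{A_k}A_\infty\xrightarrow{\iota}N'.
\]
Let $I$ be the image in the statement. By \eqref{gamma} and Remark \ref{decomposition}, $p^{3\ep}I$ is a subquotient of $H^b(\Gamma,Q_l)$. Since $l=O(j)$, the proposition follows.
\end{proof}

\section{Congruence subgroups on the Drinfeld tower}\label{sec drinfeld}

From now on, we put
\[
j(m)\coloneqq m+\lceil\sqrt m\rceil.
\]

\subsection{The action on local cohomology}

\begin{setting}\label{setting drinfeld}
Let $W\subset\cM$ be a quasi-compact open subset stable under $G^\circ\times H_{m_0}$. Its image in $\Omega\subset\bA^d_C$ is bounded. We choose affine coordinates $T_1,\dots,T_d$ on $\bA^d_C$ such that this image lies in the polydisc $\bD\coloneqq\{|T_i-1|\leq|p|\}\subset\bT$.

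Let $Y\subset W/H_{m_0}$ be an affinoid open subset which is standard over $\bT$. For $m\geq m_0$, let $Y^m$ be its preimage in $W/H_m$. By Lemma \ref{radius}, there is a constant $a_0$ such that $Y^m$ has radius $p^{-a(m)}$, where $a(m)\coloneqq a_0+\lambda(m)$.

Since $G$ acts by projective linear transformations, we can choose an integer $c_1$ with the following property: for $i>c_1$, the group $G_i$ stabilizes $Y$ and $\bD$, and moves each point of $\bD$ by at most $p^{c_1-i}$.
\end{setting}

\begin{lem}\label{sheets}
In Setting \ref{setting drinfeld}, there is a constant $c$ such that, for all $m\geq m_0$, the group $G_{a(m)+c}$ stabilizes each sheet of $Y^m$ of radius $p^{-a(m)}$.
\end{lem}

\begin{proof}
The group $G_{a(m)+c_1}$ stabilizes each polydisc of radius $p^{-a(m)}$ in $\bD$, and so permutes the sheets over it. Let $R\geq1$ bound the cardinalities of the fibers of $Y\to\bT$, and put $c\coloneqq c_1+R$. When a pro-$p$ group acts on a set with at most $R$ elements, all $p^R$-th powers act trivially. This proves the case $m=m_0$.

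Assume the assertion for $m$, and put $i\coloneqq a(m+1)+c-1$. Let $S$ be a sheet of $Y^{m+1}$ over a polydisc $B$ of radius $p^{-a(m+1)}$, and let $\overline S$ be its image in $Y^m$. The group $G_i$ stabilizes $B$, since $c>c_1$. It also stabilizes the sheet of radius $p^{-a(m)}$ containing $\overline S$, since $i\geq a(m)+c$. Hence it stabilizes $\overline S$.

The sheets of $Y^{m+1}$ over $\overline S$ form a torsor under $H_m/H_{m+1}$. The actions of $G$ and $H$ commute, so $G_i$ acts on this torsor through a homomorphism $G_i\to H_m/H_{m+1}$. The target is killed by $p$. Therefore $G_{i+1}$ stabilizes $S$.
\end{proof}

\begin{prop}\label{trivial action}
In Setting \ref{setting drinfeld}, let $b\geq0$. For large $m$, there is an $\cO_C$-submodule $I_m\subset H^b(Y^m,\cO^+/p)$ on which $G_{j(m)}$ acts trivially, such that the sequence $H^b(Y^m,\cO^+/p)/I_m$ is null.
\end{prop}

\begin{proof}
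Put $l\coloneqq j(m)-c_1-2$, and let $I_m$ be the image of
\[
H^b(\Gamma/p^l\Gamma,\cO^+(Y^m_l)/p)\to H^b(Y^m,\cO^+/p).
\]
Since $l-a(m)\to\infty$, the cokernels form a null sequence by Lemma \ref{finite level}.

Take $m$ so large that $l\geq a(m)$ and $j(m)\geq a(m)+c$, where $c$ is as in Lemma \ref{sheets}. Let $g\in G_{j(m)}$. The function $g^*T_i/T_i$ lies in $1+p^{l+2}\cO^+(Y^m)$. The binomial series gives a $p^l$-th root $u_i\in1+p^2\cO^+(Y^m)$ of it. With $u\coloneqq(u_1,\dots,u_d)$, the formula
\[
\widetilde g(y,\theta)\coloneqq(gy,u(y)\theta)
\]
defines an automorphism of $Y^m_l$ which lifts $g$ and commutes with $\Gamma$. By functoriality, it suffices to show that $\widetilde g$ acts trivially on $\cO^+(Y^m_l)/p$.

Let $f\in\cO^+(Y^m_l)$ and $(y,\theta)\in Y^m_l(C)$. By Lemma \ref{sheets}, $gy$ lies on the sheet through $y$. In the notation of Construction \ref{disc}, this means
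\[
(y,\theta)=\phi_{y,\theta}(1),\qquad\widetilde g(y,\theta)=\phi_{y,\theta}(u(y)).
\]
The function $f\circ\phi_{y,\theta}$ is bounded by $1$ on a polydisc of radius at least $|p|$ centered at $1$, whereas $|u_i(y)-1|\leq|p|^2$. Hence its values at $1$ and at $u(y)$ differ by at most $|p|$. This proves $\widetilde g^*f-f\in p\cO^+(Y^m_l)$.
\end{proof}

\subsection{Approximation by finite-dimensional coefficients}

\begin{construction}\label{tower}
Let $\pi$ be an admissible representation of $G$. For each $m$, we define a sequence of morphisms
\[
\pi=\pi_{m,0}\to\pi_{m,1}\to\pi_{m,2}\to\cdots
\]
in $D^+(G^\circ)$. Write $j=j(m)$. Given $\pi_{m,s}$, let $P_{m,s}$ be the inflation to $G^\circ$ of $R\Gamma(G_j,\pi_{m,s})\in D^+(G^\circ/G_j)$. We complete the counit of adjunction to a distinguished triangle
\[
P_{m,s}\to\pi_{m,s}\to\pi_{m,s+1}\to P_{m,s}[1].
\]
\end{construction}

\begin{lem}\label{tower properties}
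Suppose that $\dim_G\pi\leq\delta$.
\begin{enumerate}
\item The complexes $\pi_{m,s}$ and $P_{m,s}$ have no cohomology in negative degrees.
\item The map $R\Gamma(G_{j(m)},\pi_{m,s})\to R\Gamma(G_{j(m)},\pi_{m,s+1})$ is zero.
\item For fixed $s$, the cohomology groups of $P_{m,s}$ are representations of $G^\circ/G_{j(m)}$ of total dimension $O(p^{\delta j(m)})$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) follows by induction on $s$, because $H^0(P_{m,s})=H^0(\pi_{m,s})^{G_j}$ injects into $H^0(\pi_{m,s})$. The unit of adjunction is a section of $R\Gamma(G_j,P_{m,s})\to R\Gamma(G_j,\pi_{m,s})$, which proves (2).

Let $h(\tau)$ denote the total dimension of $H^*(G_j,\tau)$. The group $G_j$ acts trivially on the cohomology of $P_{m,s}$, whose total dimension is $h(\pi_{m,s})$. By the above splitting and Lemma \ref{growth}(1),
\[
h(\pi_{m,s+1})\leq h(P_{m,s})\leq2^\nu h(\pi_{m,s}).
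\]
Since $h(\pi)=O(p^{\delta j})$ by Lemma \ref{growth}(2), we obtain (3).
\end{proof}

\begin{prop}\label{essentially null}
Let $W\subset\cM$ be a quasi-compact open subset stable under $G^\circ$, and let $i\geq0$. The sequences
\[
\Big(H^i\big([W/(G^\circ\times H_m)],\pi_{m,s}\otimes\cO^+/p\big)\Big)_m
\]
form an essentially null direct system indexed by $s$.
\end{prop}

\begin{proof}
Choose $m_0$ and coordinates as in Setting \ref{setting drinfeld}. By the local structure of \'etale maps (\cite[Lemma 2.2.8]{hub96}), $W/H_{m_0}$ has a finite cover by standard affinoids. Their intersections are again standard, since they are open and closed in the corresponding fiber products over $\bT$. All of them are stable under $G_{j(m)}$ for large $m$.

We use \eqref{switch}, the Hochschild--Serre spectral sequence for $G_{j(m)}\subset G^\circ$, and the \v{C}ech spectral sequence. These lie in the first quadrant by Lemma \ref{tower properties}(1). Note that an equivariant map killed by $p^\ep$ induces maps killed by $p^\ep$ on group cohomology, whatever the group is. By Remark \ref{serre}, it therefore suffices to treat the systems
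\[
H^i([Y^m/G_{j(m)}],\pi_{m,s}\otimes\cO^+/p)
\]
with $Y$ as in Setting \ref{setting drinfeld}. By \eqref{projection}, they are the abutment of a spectral sequence with
\[
E_2^{a,b}=H^a\big(G_{j(m)},\pi_{m,s}\otimes H^b(Y^m,\cO^+/p)\big).
\]
Let $I_m$ be as in Proposition \ref{trivial action}. Since $G_{j(m)}$ acts trivially on it,
\[
H^a(G_{j(m)},\pi_{m,s}\otimes I_m)=H^a(G_{j(m)},\pi_{m,s})\otimes I_m,
\]
and the transition maps of this system vanish by Lemma \ref{tower properties}(2). The corresponding groups for the quotient $H^b(Y^m,\cO^+/p)/I_m$ are null sequences. Hence each $E_2^{a,b}$ is essentially null.
\end{proof}

\section{Dimension bounds for the Jacquet--Langlands functor}\label{sec proof}

\subsection{The proof of Theorem \ref{thmA}}

Let $\pi$ be a nonzero admissible representation of $G$. We use the terminology of \S\ref{subsec small} with $\delta\coloneqq\dim_G\pi$. A quasi-compact open subset $U\subset X$ is stable under $H_m$ for large $m$, so we can define a sequence
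\[
E^i(U)\coloneqq\big(H^i([U/H_m],\cF_\pi\otimes\cO^+/p)\big)_m.
\]

\begin{prop}\label{locally small}
For every $x\in X^{\mathrm B}$ and $i\geq0$, the system $E^i(U)$ indexed by the neighborhoods of $x$ is essentially small.
\end{prop}

\begin{proof}
By Lemma \ref{section}, we can fix a section of $\cM/G^\circ\to X$ over a neighborhood $U_0$ of $x$. It suffices to consider neighborhoods $U\subset U_0$. Let $W_U\subset\cM$ be the preimage of the image of $U$ under this section. It is a $G^\circ$-torsor over $U$, and it is stable under $H_m$ for large $m$. For a family $\tau=(\tau_m)$ of objects of $D^+(G^\circ)$, put
\[
E^i(U,\tau)\coloneqq\big(H^i([W_U/(G^\circ\times H_m)],\tau_m\otimes\cO^+/p)\big)_m.
\]
By \eqref{switch}, $E^i(U,\pi)=E^i(U)$. We write $\pi_s$ and $P_s$ for the families in Construction \ref{tower}.

First, let $\sigma=(\sigma_m)$ be a family of representations of $G^\circ/G_{j(m)}$ of dimension $O(p^{\delta j(m)})$. We claim that $U\mapsto E^i(U,\sigma)$ is essentially small. Choose affine coordinates near $x$ with $|T_t(x)-1|<|p|$ for all $t$. Every neighborhood of $x$ contains a pair of neighborhoods $U'\subset U$ as in Setting \ref{setting local}. Since
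\[
j(m)^dp^{\delta j(m)}=p^{(\delta+o(1))m},
\]
Proposition \ref{local estimate} shows that the images $I_m$ of
\[
H^b(U,\cF_{\sigma_m}\otimes\cO^+/p)\to H^b(U',\cF_{\sigma_m}\otimes\cO^+/p)
\]
form a small sequence. The induced map on $H^a(H_m,-)$ factors through $H^a(H_m,I_m)$. By Lemma \ref{growth}(1), this is a subquotient of a direct sum of $\binom{\nu}{a}$ copies of $I_m$, so it is also small. The claim follows from Remark \ref{serre} and the spectral sequence
\[
H^a\big(H_m,H^b(U,\cF_{\sigma_m}\otimes\cO^+/p)\big)\Longrightarrow E^{a+b}(U,\sigma)_m.
\]

By Lemma \ref{tower properties}, the claim applies to each cohomology group of $P_s$. Hence $U\mapsto E^i(U,P_s)$ is essentially small for every $s$. Put
\[
L_s(U)\coloneqq\ker\big(E^i(U,\pi)\to E^i(U,\pi_s)\big).
\]
The triangles in Construction \ref{tower} give a filtration of $L_s(U)$, functorial in $U$, whose graded pieces are subquotients of $E^i(U,P_0),\dots,E^i(U,P_{s-1})$. Thus $U\mapsto L_s(U)$ is essentially small for every $s$.

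Now fix $U$. By Proposition \ref{essentially null}, there is an $s$ such that $E^i(U)/L_s(U)$ is null. For this $s$, choose a neighborhood $U'\subset U$ of $x$ such that $L_s(U)\to L_s(U')$ is small. The image of $E^i(U)\to E^i(U')$ is then an extension of a null sequence by a small one, and so it is small.
\end{proof}

\begin{thm}\label{main}
For every $i\geq0$, we have $\dim_H\cJ^i(\pi)\leq\dim_G\pi$.
\end{thm}

\begin{proof}
By Proposition \ref{locally small} and Lemma \ref{wilder}, the sequence $E^i(X)$ is small for every $i$. By Theorem \ref{scholze} and \eqref{projection}, the map
\[
H^i(H_m,\cJ(\pi))\otimes\cO_C/p\to E^i(X)_m
\]
is an almost isomorphism. It is injective, because $\cO_C/p$ has no nonzero almost zero element. Therefore
\[
\dim_{\bF_p}H^i(H_m,\cJ(\pi))\leq w_{1/2}(E^i(X)_m)\leq p^{(\delta+o(1))m}.
\]
The cohomology groups of $\cJ(\pi)$ are admissible by Theorem \ref{scholze}. Hence Lemma \ref{converse} gives the assertion.
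\end{proof}

\subsection{The proof of Theorem \ref{thmB}}

\begin{cor}[cf.\ {\cite[Proposition 4.9]{hm22}}]\label{top degree}
If $\pi$ is admissible and has a central character, then $\cJ^{2d}(\pi)$ is finite-dimensional.
\end{cor}

\begin{proof}
We recall the argument of Hansen and Mann. Let $\cS$ be Kohlhaase's derived smooth duality, for either group. For admissible $V$, the representation $\cS^a(V)$ is admissible of Gelfand--Kirillov dimension at most $a$, with equality when $a$ is the dimension of $V$ (\cite{koh17}, \cite[\S3]{hm22}). By \cite[Theorem 1.2]{hm22}, up to a Tate twist,
\[
M\coloneqq\cS(\cJ(\pi)[2d])\cong\cJ(\cS(\pi)).
\]

Suppose that $c\coloneqq\dim_H\cJ^{2d}(\pi)>0$. The kernel of $\cS^c(\cJ^{2d}(\pi))\to H^c(M)$ is built from subquotients of representations $\cS^a(\cJ^b(\pi))$ with $a\leq c-2$. Hence $\dim_HH^c(M)\geq c$.

On the other hand, $H^c(M)$ is built from subquotients of the representations $\cJ^i(\cS^{c-i}(\pi))$. For $i>0$, these have dimension less than $c$ by Theorem \ref{main}. For $i=0$, we get $\cS^c(\pi)^{\mathrm{SL}_n(F)}$ by \cite[Proposition 4.7]{sch18}. Since $\cS^c(\pi)$ has a central character, an open subgroup of $G$ acts trivially on this space, so it is finite-dimensional. This is a contradiction.
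\end{proof}

The functors $\cJ^i$ are defined on smooth $\bZ/p^s$-representations by the same formula as before.

\begin{cor}\label{banach}
With the notation of Theorem \ref{thmB}(2), the representation $A/p$ is admissible, and $\dim_H(A/p)\leq\dim_G(\Pi^\circ/p)$.
\end{cor}

\begin{proof}
There are exact sequences, compatible as $s$ varies,
\[
\cJ^i(\Pi^\circ/p^s)\xrightarrow{p}\cJ^i(\Pi^\circ/p^{s+1})\to\cJ^i(\Pi^\circ/p).
\]
Their terms are admissible, and hence artinian as representations of $H_0$. By the Mittag-Leffler condition, the inverse limit is exact. Thus $A/p$ embeds in $\cJ^i(\Pi^\circ/p)$, and Theorem \ref{main} applies.
\end{proof}

\appendix

\section{Some lemmas on uniform groups}

Let $K$ be a uniform pro-$p$ group of dimension $\nu$, and let $\fm$ be the maximal ideal of $\Lambda\coloneqq\bF_p[[K]]$. Recall that $S\coloneqq\gr_\fm\Lambda=\bF_p[x_1,\dots,x_\nu]$ (\cite[Chapter 7]{ddms}). Estimates of the following kind are well known (cf.\ \cite{ce09,ep20}); we give proofs of the forms used above.

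\begin{lem}\label{growth}\noindent
\begin{enumerate}
\item The $\Lambda$-module $\bF_p$ has a free resolution whose $a$-th term has rank $\binom{\nu}{a}$.
\item If $V$ is admissible and $\dim_KV\leq\delta$, then $\sum_a\dim_{\bF_p}H^a(K_m,V)=O(p^{\delta m})$.
\end{enumerate}
\end{lem}

\begin{proof}
For a finitely generated $\Lambda$-module $M$, a finite graded free resolution of $\gr M$ lifts to a filtered free resolution of $M$. Applied to the Koszul resolution of $\bF_p$, this gives (1).

For (2), we may assume $\delta\leq\nu$. Put $M\coloneqq V^\vee$ and $q\coloneqq p^m$. The dual of $H^a(K_m,V)$ is $\mathrm{Tor}^\Lambda_a(\bF_p[K/K_m],M)$, and $\gr\bF_p[K/K_m]=S/(x_1^q,\dots,x_\nu^q)$. Using a filtered resolution as above, we are reduced to bounding the total dimension of the Koszul homology $H_*(x_1^q,\dots,x_\nu^q;\gr M)$.

We extend scalars to $\overline\bF_p$. A linear change of variables does not change the ideal $(x_1^q,\dots,x_\nu^q)$. Hence we may assume that $\gr M/(x_1,\dots,x_\delta)$ is finite-dimensional. In the derived category, the Koszul complex of $x_1^q,\dots,x_\delta^q$ on $\gr M$ is a successive extension of $q^\delta$ copies of that of $x_1,\dots,x_\delta$. Its homology therefore has total dimension $O(q^\delta)$. Adding each remaining variable at most doubles this dimension.
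\end{proof}

\begin{lem}\label{converse}
Let $V\in D^+(K)$ have admissible cohomology groups, concentrated in nonnegative degrees. Suppose that $\dim_{\bF_p}H^i(K_m,V)\leq p^{(\delta+o(1))m}$ for every $i$. Then $\dim_KH^i(V)\leq\delta$ for every $i$.
\end{lem}

\begin{proof}
We use induction on $i$. The hypercohomology spectral sequence gives
\[
\dim_{\bF_p}H^i(V)^{K_m}\leq\dim_{\bF_p}H^i(K_m,V)+\sum_{b<i}\dim_{\bF_p}H^{i-b+1}(K_m,H^b(V)).
\]
By the induction hypothesis and Lemma \ref{growth}(2), the right-hand side is at most $p^{(\delta+o(1))m}$.

Put $M\coloneqq H^i(V)^\vee$. Since $g^{p^m}-1=(g-1)^{p^m}$ in $\Lambda$, the coinvariants $M_{K_m}$ surject onto $M/\fm^{p^m}M$. For large $q$, the dimension of $M/\fm^qM$ is a polynomial in $q$ of degree $\dim_KH^i(V)$. This degree is therefore at most $\delta$.
\end{proof}

\end{document}
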